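\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Fact}[Lemma]{Fact}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Example}[Lemma]{Example}
\newtheorem{Question}{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathbb O}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\bG}{\mathbf G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\hgt}{ht}

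\title{A uniform multiplicity theorem for arbitrary nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a closed subgroup of a real reductive Lie group $G$.
Kobayashi and Oshima bounded the multiplicities in $C^\infty(G/H)$ when $G_\C/H_\C$ is spherical, and Tauchi bounded those of degenerate principal series when $H_\C$ has finitely many orbits on a partial flag variety.
In this article we give a bound for an arbitrary irreducible representation $\pi$, in terms of the nilpotent orbit $\OO$ attached to its annihilator.
If $\dim(\OO\cap\h^\perp)\le\frac12\dim\OO$, then $\pi$ occurs in $C^\infty(G/H,\tau)$ at most $C\cdot e(\pi)\cdot\dim\tau$ times, where $e(\pi)$ is the Bernstein degree and $C$ depends only on the Lie algebra of $G$.
If the inequality is strict, then $\pi$ does not occur.
This proves a conjecture of Aizenbud and Gourevitch, under a weaker hypothesis than theirs.
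We also show that the associated variety of every simple module, holonomic or not, meets the orbit attached to its annihilator.
\end{abstract}

\noindent{\bf Keywords}: multiplicity, nilpotent orbit, primitive ideal, associated variety, Bernstein degree, branching law.\\
{\bf MSC2020}: primary 22E46; secondary 17B35, 17B08, 22E45.

\section{Introduction}

Let $G$ be a real reductive Lie group in the Harish-Chandra class, $K$ a maximal compact subgroup, and $H$ a closed subgroup.
We bound the multiplicity of an irreducible representation of $G$ in the regular representation on $G/H$ by its Bernstein degree, assuming one inequality for one nilpotent orbit.
The next two subsections describe the earlier results that lead to this problem. Our results are in Section \ref{main}.

German letters denote \emph{complexified} Lie algebras, and $\h^\perp\subset\g^*$ is the annihilator of $\h$.
We write $\hat G_{\rm smooth}$ for the set of irreducible smooth admissible Fr\'echet representations of moderate growth, up to equivalence.
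For a finite-dimensional representation $\tau$ of $H$, the space of smooth sections of the associated bundle is denoted by $C^\infty(G/H,\tau)$.

\subsection{Uniform Bounds and Flag Varieties}

For algebraic $G$ and $H$, Kobayashi and Oshima proved the following.

\begin{Fact}[{\cite[Thm.\ B]{KO}}]\label{KO}
The variety $G_\C/H_\C$ is spherical if and only if there is $C>0$ such that
$\dim\Hom_G(\pi,C^\infty(G/H,\tau))\le C\dim\tau$
for all $\pi\in\hat G_{\rm smooth}$ and all irreducible finite-dimensional $\tau$.
\end{Fact}

A non-spherical space can still have controlled multiplicities for small representations.
Tauchi showed this for representations induced from a parabolic subgroup $Q$.

\begin{Fact}[\cite{Ta}]\label{Ta}
If $\#(H_\C\backslash G_\C/Q_\C)<\infty$, then there is $C>0$ such that
\[
\dim\Hom_G(C^\infty(G/Q,\eta),C^\infty(G/H,\tau))\le C\cdot\dim\eta\cdot\dim\tau
\]
for all irreducible finite-dimensional representations $\eta$ of $Q$ and $\tau$ of $H$.
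\end{Fact}

The proof uses holonomic $\cD$-modules, as does the earlier work \cite{AGM}.
Kobayashi \cite{Kob} and Kitagawa \cite{Ki} obtained further bounded multiplicity theorems for small representations.

\subsection{Finite Multiplicity and Nilpotent Orbits}

Let $\pi\in\hat G_{\rm smooth}$, with Harish-Chandra module $\pi_K$.
The variety of the ideal $\Ann\pi_K\subset U(\g)$ is the closure of one nilpotent orbit $\OO(\pi)\subset\g^*$.
For an irreducible $C^\infty(G/Q,\eta)$ it is the Richardson orbit $\OO_Q$.
Many nilpotent orbits are not Richardson, and for these there is no flag variety on which to count orbits.
Aizenbud and Gourevitch found a condition that makes sense for every orbit.

\begin{Definition}[\cite{AG}]
The space $G/H$ is \emph{$\overline\OO$-spherical} if
$\dim(\OO'\cap\h^\perp)\le\frac12\dim\OO'$ for every orbit $\OO'\subset\overline\OO$.
\end{Definition}

\begin{Fact}[\cite{AG,GS}]\label{AG}
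Let $G$ and $H$ be algebraic.
\begin{enumerate}[(1)]
\item $G/H$ is $\overline{\OO_Q}$-spherical if and only if $\#(H_\C\backslash G_\C/Q_\C)<\infty$.
\item If $G/H$ is $\overline{\OO(\pi)}$-spherical, then $\Hom_G(\pi,C^\infty(G/H,\tau))$ is finite-dimensional.
\item If $G/H$ is $\overline{\OO(\pi)}$-spherical and $\pi$ occurs in $C^\infty(G/H)$, then
$\dim(\OO(\pi)\cap\h^\perp)=\frac12\dim\OO(\pi)$.
\end{enumerate}
\end{Fact}

Part (2) gives no estimate.
A constant bound is impossible, as one sees by taking $\OO=\{0\}$ and $H$ trivial.
In the introduction of \cite{AG}, Aizenbud and Gourevitch propose as a conjecture an affirmative answer to the following question.

\begin{Question}\label{Q}
Suppose that $G/H$ is $\overline{\OO(\pi)}$-spherical.
Is the multiplicity of $\pi$ bounded by a sum of the multiplicities in the associated cycle of $\pi$, taken with coefficients of geometric nature?
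\end{Question}

\subsection{Main Theorems}\label{main}

Write $\sum_i m_i[Z_i]$ for the associated cycle of $\pi_K$.
The \emph{Bernstein degree} of $\pi$ is $e(\pi)=\sum_i m_i\deg Z_i$.
We use the convention $\dim\emptyset=-\infty$.

\begin{Theorem}\label{A}
There is a constant $C$, depending only on $\g$, with the following property.
Let $H$ be any closed subgroup of $G$, let $\tau$ be a finite-dimensional representation of $H$, and let $\pi\in\hat G_{\rm smooth}$.
\begin{enumerate}[(1)]
\item If $\dim(\OO(\pi)\cap\h^\perp)\le\frac12\dim\OO(\pi)$, then
\[
\dim\Hom_G(\pi,C^\infty(G/H,\tau))\le C\cdot e(\pi)\cdot\dim\tau .
\]
\item If $\dim(\OO(\pi)\cap\h^\perp)<\frac12\dim\OO(\pi)$, then $\Hom_G(\pi,C^\infty(G/H,\tau))=0$.
\end{enumerate}
\end{Theorem}

Part (1) answers Question \ref{Q} affirmatively, with coefficients $C\deg Z_i$.
The constant is explicit (see \eqref{c}) and does not depend on $H$, which need not be algebraic.
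Nothing is assumed about the orbits in the boundary of $\OO(\pi)$, so even the finiteness assertion strengthens Fact \ref{AG} (2).
Part (2) has no sphericity hypothesis: for \emph{every} closed subgroup $H$, a representation $\pi$ can occur on $G/H$ only if $\OO(\pi)$ meets $\h^\perp$, and does so in at least half its dimension.

\begin{Example}
Let $G$ be the double cover of $Sp(2n,\mathbb R)$ with $n\ge2$, and let $H$ be a Cartan subgroup.
The minimal orbit $\OO\simeq(\C^{2n}\setminus\{0\})/\pm1$ is not Richardson.
In suitable coordinates $\OO\cap\h^\perp$ is given by $x_1y_1=\dots=x_ny_n=0$, so it has dimension $n$.
Hence Theorem \ref{A} (1) applies to all $\pi$ with $\OO(\pi)=\OO$, although $H_\C$ has infinitely many orbits on $G_\C/Q_\C$ for every proper parabolic subgroup $Q$.
\end{Example}

Applied to the diagonal subgroup of $G\times G'$, the theorem gives the following result on branching laws.

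\begin{Corollary}\label{branch}
Let $G'\subset G$ be a closed subgroup in the Harish-Chandra class, and ${\rm pr}\colon\g^*\to\g'^*$ the restriction map.
For $\pi\in\hat G_{\rm smooth}$ and $\pi'\in\hat G'_{\rm smooth}$, put
\[
\delta=\dim\bigl(\OO(\pi)\cap{\rm pr}^{-1}\OO(\pi')\bigr)-\tfrac12\bigl(\dim\OO(\pi)+\dim\OO(\pi')\bigr).
\]
If $\delta\le0$, the space of continuous $G'$-invariant bilinear forms on $\pi\times\pi'$ has dimension at most $C\,e(\pi)e(\pi')$, where $C$ depends only on $\g$ and $\g'$.
If $\delta<0$, this space is zero.
In particular, a nonzero form exists only if $\OO(\pi')\subset{\rm pr}(\OO(\pi))$.
\end{Corollary}

Theorem \ref{A} follows from two results on simple $U(\g)$-modules.
We write $\cV(M)$, $d(M)$ and $e(M)$ for the associated variety, the Gelfand--Kirillov dimension and the Bernstein degree of a module $M$.

\begin{Theorem}\label{B}
Let $M$ be a simple $U(\g)$-module and $\OO$ the orbit attached to $\Ann M$.
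Let $\h\subset\g$ be a subalgebra and $\tau$ a finite-dimensional $\h$-module.
If $d(M)+\dim(\OO\cap\h^\perp)\le\dim\OO$, then
\[
\dim\Hom_\h(M,\tau)\le C\cdot e(M)\cdot\dim\tau ,
\]
where $C$ depends only on $\g$. If the inequality in the hypothesis is strict, then $\Hom_\h(M,\tau)=0$.
\end{Theorem}

\begin{Theorem}\label{C}
Let $M$ be a simple $U(\g)$-module and $\OO$ the orbit attached to $\Ann M$.
Then every irreducible component of $\cV(M)$ of maximal dimension meets $\OO$.
Consequently $\overline\OO$ is the closure of ${\rm Int}(\g)\cdot\cV(M)$.
\end{Theorem}

Theorem \ref{C} is known for highest weight and Harish-Chandra modules \cite{BoB,Jo,V91}, and for holonomic modules by work of Losev \cite{Lo}, who also proved a Bernstein inequality for all modules.
We know of no reference for the general case.
It is the non-holonomic case, in the form of Proposition \ref{top}, that allows us to ignore the boundary of $\OO$.

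\begin{Remark}
Counting $K$-types shows that the Bernstein degree of $C^\infty(G/Q,\eta)$ is at most a constant times $\dim\eta$.
Thus, when this representation is irreducible, Theorem \ref{A} and Fact \ref{AG} (1) recover Fact \ref{Ta} with a constant independent of $H$.
Theorem \ref{A} does not replace Facts \ref{KO} and \ref{Ta} in general, since their bounds can be better for representations attached to smaller orbits.
We also claim no converse: by \cite[Thm.\ A]{KO}, real spherical spaces have finite multiplicities even if they fail the complex dimension condition.
\end{Remark}

\begin{Remark}
Both theorems rest on one dimension inequality, Proposition \ref{triangle}.
It is modelled on Joseph's counting proof of Bernstein's inequality and Gabber's extension of it to algebraic Lie algebras (see \cite[Ch.\ 8, 9]{KL}); Bavula's filter dimension \cite{Ba} is a related notion.
Its shape is that of Ruzsa's triangle inequality for sumsets.
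The new point is a density lemma whose constant is the same for all primitive ideals.
The idea of studying the growth of multiplicities under translation, used in Section \ref{AV}, goes back to Jantzen and Joseph (see \cite{Ja}).
\end{Remark}

Section \ref{prelim} collects the facts we use.
In Section \ref{tensor} we estimate tensor products over a primitive quotient of $U(\g)$.
Theorem \ref{C} is proved in Section \ref{AV}, and Theorems \ref{B} and \ref{A} in Section \ref{proofs}.
Section \ref{whit} treats characters of Whittaker type, about which \cite{AG} also asks.

\section{Preliminaries on $U(\g)$-modules and $\cD$-modules}\label{prelim}

Put $U=U(\g)$ and $\bG={\rm Int}(\g)$, and let $(U_j)$ be the standard filtration.
Let $\ell$ be the semisimple rank of $\g$, and $\kappa$ the largest height of a root ($\kappa=1$ if there are no roots).
We set
\begin{equation}\label{c}
c=(2\ell+5)\kappa+1,\qquad C=(2c)^{\dim\g}.
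\end{equation}

\subsection{Dimension and degree}

Let $M\ne0$ be a finitely generated $U$-module, with a finite-dimensional generating subspace $M'$. Then
\begin{equation}\label{hilb}
\dim U_jM'\sim\frac{e(M)}{d(M)!}\,j^{d(M)}\qquad(j\to\infty).
\end{equation}
For any good filtration, $\cV(M)\subset\g^*$ is the support of $\gr M$, and $d(M)=\dim\cV(M)$.
If $Z$ is an irreducible component of $\cV(M)$, then $\mult_Z(M)$ is the length of $\gr M$ at the generic point of $Z$. We have
\[
e(M)=\sum_{\dim Z=d(M)}\mult_Z(M)\deg Z .
\]
The same notation is used for right modules and for graded $S(\g)$-modules.

\subsection{Primitive ideals}

From now on $I$ is a primitive ideal of $U$, $A=U/I$, and $A_j$ is the image of $U_j$.
The center of $U$ acts on $A$ by scalars, and $\bG$ acts rationally on $A$.

\begin{Fact}\label{prim}
\begin{enumerate}[(1)]
\item The ring $A$ is prime and has finite length as a bimodule \cite{Ja}.
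\item $\cV(A)$ is the closure of one nilpotent orbit $\OO$ \cite{BoB,Jo}.
\item If $I$ is the annihilator of an irreducible Harish-Chandra module $M$, then $d(M)=\frac12\dim\OO$ \cite{V78,V91}.
\end{enumerate}
\end{Fact}

We write $\dim\OO=2k$.
Let $J$ be a minimal nonzero two-sided ideal of $A$.
Since $A$ is prime, $J$ lies in every nonzero ideal, and $J^2=J$.
Also $JM=M$ for every simple module $M$ with annihilator $I$.
We fix an irreducible $\bG$-submodule $J_0\subset J$, with highest weight $\nu$. Then $J=AJ_0A$.

Let $F_\lambda$ be the irreducible $\bG$-module with highest weight $\lambda$. The height $\hgt\lambda$ is the sum of the coefficients of $\lambda$ in the basis of simple roots.

\begin{Fact}[Kostant \cite{Kos}]\label{kostant}
The module $F_\lambda$ does not occur in $S(\g)/S(\g)S(\g)^{\bG}_+$ in any degree greater than $\hgt\lambda$.
\end{Fact}

The algebra $\gr A$ is a quotient of $S(\g)/S(\g)S(\g)^{\bG}_+$.
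So the $F_\lambda$-isotypic component $A[\lambda]$ of $A$ satisfies
\begin{equation}\label{iso}
A[\lambda]\subset A_{\hgt\lambda}.
\end{equation}

\subsection{$\cD$-modules on the flag variety}

Let $\cB$ be the flag variety of $\g$, and $b=\dim\cB$.
Let $\cL$ be its anticanonical bundle, which is ample and $\bG$-equivariant.
The moment map $\mu\colon T^*\cB\to\g^*$ is projective.

\begin{Fact}[Beilinson--Bernstein \cite{BB}]\label{BB}
Let $\mathfrak m$ be the intersection of $I$ with the center of $U$.
There is a $\bG$-equivariant sheaf $\cD$ of twisted differential operators on $\cB$ such that $\Gamma(\cB,\cD)=U/U\mathfrak m$, and such that $\Gamma(\cB,\cL^n\otimes_{\mathcal O}\cdot\,)$ is exact on quasi-coherent $\cD$-modules for every $n\ge0$.
\end{Fact}

\begin{Fact}[\cite{Ga}]\label{inv}
Every irreducible component of the characteristic variety of a coherent $\cD$-module is coisotropic.
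\end{Fact}

\begin{Fact}[see {\cite[Ch.\ 3]{CG}}]\label{springer}
For nilpotent $\xi\in\g^*$, we have $\dim\mu^{-1}(\xi)=b-\frac12\dim(\bG\cdot\xi)$.
\end{Fact}

\section{Upper bound of the dimensions of tensor products}\label{tensor}

We begin with a quantitative form of the Jacobson density theorem for the bimodule $A$.
The ideal $I$ affects only the threshold for $j$, and not the constant $c$.

\begin{Lemma}\label{density}
Let $j\ge\hgt\nu$. For every linear map $\psi\colon A_j\to J_0$ there are finitely many $u_s,v_s\in A_{cj}$ such that
\[
\psi(a)=\sum_s u_s\,a\,v_s\qquad\text{for all }a\in A_j .
\]
\end{Lemma}

\begin{proof}
Let $a_1,\dots,a_r$ be a basis of $A_j$, and put $t=(a_1,\dots,a_r)\in A^{\oplus r}$.
We must show that $J_0^{\oplus r}$ lies in $A_{cj}\,t\,A_{cj}$. Here and below, products of subspaces denote linear spans.

\emph{Step 1: the bimodule $T=AtA$ contains $J^{\oplus r}$.}
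The bimodule $J$ is simple and has countable dimension, so its endomorphisms are scalars.
Hence $T\cap J^{\oplus r}=J\otimes W$ for a subspace $W\subset\C^r$.
Suppose that a linear form $(w_1,\dots,w_r)$ vanishes on $W$.
Since $Jt\subset T\cap J^{\oplus r}$, we get $J\cdot\sum_iw_ia_i=0$.
As $A$ is prime, all $w_i$ vanish. Thus $W=\C^r$.

\emph{Step 2: the $\bG$-module $V=\ad(U)t$ lies in $A_p\,t\,A_p$, where $p=(2\ell+4)\kappa j$.}
The weights of $A_j$ have heights between $-\kappa j$ and $\kappa j$.
So a product of more than $2\kappa j$ positive root vectors acts by zero on $A_j$, and likewise for negative root vectors.
Each of the $\ell$ fundamental coweights acts semisimply on $A_j$, with integer eigenvalues between $-\kappa j$ and $\kappa j$. It therefore satisfies a polynomial of degree $2\kappa j+1$.
The center of $\g$ acts by zero.
By the Poincar\'e--Birkhoff--Witt theorem, $U$ and $U_p$ have the same image in ${\rm End}(A_j)$ under $\ad$.
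Hence $V=\ad(U_p)t\subset A_p\,t\,A_p$.

\emph{Step 3.}
Since $V$ is $\ad$-stable, $T=AV$. So multiplication $A\otimes V\to T$ is a surjective $\bG$-map.
By Step 1, $J_0^{\oplus r}$ lies in the $F_\nu$-isotypic component of $T$.
This component lies in the sum of the spaces $A[\lambda]V$ for which $F_\nu$ occurs in $F_\lambda\otimes V$.
Such a $\lambda$ is a weight of $F_\nu\otimes V^*$, so $\hgt\lambda\le\hgt\nu+\kappa j\le(\kappa+1)j$.
By \eqref{iso} and Step 2,
\[
J_0^{\oplus r}\subset A_{(\kappa+1)j}V\subset A_{(\kappa+1)j+p}\,t\,A_p\subset A_{cj}\,t\,A_{cj}.\qedhere
\]
\end{proof}

Let $X$ be a right $A$-module and $Y$ a left $A$-module.
For subspaces $X'\subset X$ and $Y'\subset Y$, put
\[
\langle X',Y'\rangle={\rm span}\{xw\otimes y\mid x\in X',\ w\in J_0,\ y\in Y'\}\subset X\otimes_AY .
\]

\begin{Proposition}\label{triangle}
If $X'$ and $Y'$ are finite-dimensional and $j\ge\hgt\nu$, then
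\[
\dim A_j\cdot\dim\langle X',Y'\rangle\le\dim(X'A_{cj})\cdot\dim(A_{cj}Y').
\]
\end{Proposition}

\begin{proof}
Consider the linear map
\[
\Phi\colon X'A_{cj}\otimes_\C A_{cj}Y'\to\Hom_\C(A_j,X\otimes_AY),\qquad
\Phi(x\otimes y)(a)=xa\otimes y .
\]
Let $f\in A_j^*$, $x\in X'$, $w\in J_0$ and $y\in Y'$.
By Lemma \ref{density} we can write $f(a)w=\sum_su_sav_s$ for all $a\in A_j$, with $u_s,v_s\in A_{cj}$. Then
\[
\Phi\Bigl(\sum_sxu_s\otimes v_sy\Bigr)(a)=f(a)\,(xw\otimes y).
\]
Thus the image of $\Phi$ contains $A_j^*\otimes_\C\langle X',Y'\rangle$.
\end{proof}

The first consequence is an analogue of B\'ezout's inequality.

\begin{Corollary}\label{bezout}
Let $X$ and $Y$ be nonzero and finitely generated, with $JY=Y$.
If $d(X)+d(Y)<2k$, then $X\otimes_AY=0$.
If $d(X)+d(Y)=2k$, then
\[
\dim X\otimes_AY\le C\,\frac{e(X)\,e(Y)}{e(A)} .
\]
\end{Corollary}

\begin{proof}
Since $Y=AJ_0Y$, every finite-dimensional subspace of $X\otimes_AY$ lies in some $\langle X',Y'\rangle$, where $X'$ and $Y'$ are finite-dimensional generating subspaces.
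Fix $X'$ and $Y'$, divide the inequality of Proposition \ref{triangle} by $j^{2k}$, and let $j\to\infty$.
By \eqref{hilb}, we get $\langle X',Y'\rangle=0$ in the first case. In the second case we get
\[
\dim\langle X',Y'\rangle\le\binom{2k}{d(X)}c^{2k}\,\frac{e(X)e(Y)}{e(A)} ,
\]
and $\binom{2k}{d(X)}c^{2k}\le(2c)^{2k}\le C$.
\end{proof}

The second consequence concerns bimodules.

\begin{Corollary}\label{bimod}
Let $B$ be a $(U,A)$-bimodule that is finitely generated as a left module, with $d(B)=2k$, and on which the adjoint action of $\g$ is locally finite.
Let $Y\neq0$ be a finitely generated $A$-module with $JY=Y$.
Then $B\otimes_AY$ is a finitely generated $U$-module. If $d(B\otimes_AY)=d(Y)$, then
\[
e(B\otimes_AY)\le(c+1)^{2k+d(Y)}\,\frac{e(B)\,e(Y)}{e(A)} .
\]
\end{Corollary}

\begin{proof}
Choose a finite-dimensional $\ad$-stable subspace $B'$ that generates $B$ on the left. Then $U_jB'=B'A_j$ for all $j$.
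Since $Y=AJ_0Y$, we can choose a finite-dimensional generating subspace $Y'\subset Y$ such that $J_0Y'$ also generates $Y$.
The space $E=\langle B',Y'\rangle$ is finite-dimensional, and
\[
U_jE=\langle B'A_j,Y'\rangle=B'\otimes A_jJ_0Y'\quad\text{in }B\otimes_AY .
\]
So $E$ generates $B\otimes_AY$.
Proposition \ref{triangle}, applied with $X'=B'A_j$, gives
\[
\dim A_j\cdot\dim U_jE\le\dim(U_{(c+1)j}B')\cdot\dim(A_{cj}Y').
\]
Compare the coefficients of $j^{2k+d(Y)}$ using \eqref{hilb}.
\end{proof}

\section{Associated varieties and translation}\label{AV}

In this section we prove Theorem \ref{C}.
We translate a module far into the dominant chamber and estimate its degree in two ways.
Involutivity gives a lower bound, which is larger when the associated variety lies in a smaller orbit.
Corollary \ref{bimod} gives an upper bound that depends only on $\OO$.

An irreducible closed subset $Z$ of the nilpotent cone meets a unique orbit in a dense subset. We denote this orbit by $\OO_Z$.

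\begin{Lemma}\label{fibre}
Let $\Lambda\subset T^*\cB$ be an irreducible closed coisotropic subvariety, and $Z=\mu(\Lambda)$. Then
\[
\dim\Lambda-\dim Z=b-\tfrac12\dim\OO_Z .
\]
\end{Lemma}

\begin{proof}
The inequality $\le$ follows from Fact \ref{springer}. We prove the opposite one.

Let $\omega$ be the symplectic form of $T^*\cB$.
It vanishes on the smooth locus of every irreducible subvariety of a fibre of $\mu$.
Indeed, such a subvariety is projective. The Liouville form pulls back to a holomorphic $1$-form on a projective resolution of it, and such a form is closed.

Take a general point $p\in\Lambda$, and put $\xi=\mu(p)\in\OO_Z$.
Then $\Lambda$ and $Z$ are smooth at $p$ and $\xi$, and $d\mu\colon T_p\Lambda\to T_\xi Z$ is surjective.
Choose a holomorphic map $s$ from a neighbourhood of $\xi$ in $\OO_Z$ to $\bG$, with $s(\xi)=1$ and $s(\xi')\cdot\xi=\xi'$.
The formula $q(p')=s(\mu(p'))^{-1}\cdot p'$ defines a holomorphic map from a neighbourhood of $p$ in $\Lambda$ to $\mu^{-1}(\xi)$.
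By the previous paragraph, $q^*\omega=0$.

Every $v\in T_p\Lambda$ can now be written as $v=x_v\cdot p+dq(v)$, where $x_v\in\g$ satisfies $x_v\cdot\xi=d\mu(v)$.
Since $\mu$ is a moment map and $\mu\circ q$ is constant, $\omega(x\cdot p,dq(v))=0$ for all $x\in\g$. Therefore
\[
\omega(v,v')=\omega(x_v\cdot p,x_{v'}\cdot p)=\pm\langle\xi,[x_v,x_{v'}]\rangle .
\]
Up to sign, $\omega|_{T_p\Lambda}$ is thus the pull-back of the Kirillov--Kostant form restricted to $T_\xi Z$. In particular the two restricted forms have the same rank.
The first has rank $2\dim\Lambda-2b$, because $\Lambda$ is coisotropic.
The second has rank at least $2\dim Z-\dim\OO_Z$. The lemma follows.
\end{proof}

Let $\cD$ be as in Fact \ref{BB}. For an $A$-module $P$ and $n\ge0$, define a $U$-module
\[
T_nP=\Gamma(\cB,\cL^n\otimes_{\mathcal O}\cD\otimes_UP).
\]
The functor $T_n$ is right exact and commutes with direct sums. Hence $T_0P=P$ and
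\begin{equation}\label{Bn}
T_nP\simeq B_n\otimes_AP,\qquad\text{where }B_n=T_nA .
\end{equation}
The $(U,A)$-bimodule $B_n$ is a quotient of $\Gamma(\cB,\cL^n\otimes\cD)$.
The latter is a rational $\bG$-module whose differential is the adjoint action.
So the adjoint action on $B_n$ is locally finite.

\begin{Lemma}\label{growth}
Let $P\ne0$ be a finitely generated $A$-module.
For large $n$, the module $T_nP$ is finitely generated and $\cV(T_nP)=\cV(P)$.
For each irreducible component $Z$ of $\cV(P)$, the function $n\mapsto\mult_Z(T_nP)$ agrees for large $n$ with a polynomial of degree exactly $b-\frac12\dim\OO_Z$.
\end{Lemma}

\begin{proof}
Put $\mathcal P=\cD\otimes_UP$.
A good filtration of $P$ induces a good filtration $(\mathcal P_i)$ of $\mathcal P$.
The corresponding coherent sheaf $\mathcal G=\gr\mathcal P$ on $T^*\cB$ is a quotient of $\mu^*\gr P$.
So its support ${\rm Ch}$ satisfies $\mu({\rm Ch})\subset\cV(P)$.

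Filter $T_nP$ by the spaces $\Gamma(\cB,\cL^n\otimes\mathcal P_i)$. There is an injection
\begin{equation}\label{grT}
\gr T_nP\hookrightarrow\Gamma(T^*\cB,\cL^n\otimes\mathcal G).
\end{equation}
Since $\mu$ is projective, the right-hand side is a finitely generated $S(\g)$-module supported in $\mu({\rm Ch})$.
So the filtration is good and $\cV(T_nP)\subset\mu({\rm Ch})$.
Taking $n=0$, we find $\mu({\rm Ch})=\cV(P)$.

The pull-back of $\cL$ is ample relative to $\mu$.
By Serre's vanishing theorem, $H^1(T^*\cB,\cL^n\otimes\mathcal G)=0$ for large $n$.
For such $n$ we have $H^1(\cB,\cL^n\otimes\gr_i\mathcal P)=0$ for all $i$, and by induction $H^1(\cB,\cL^n\otimes\mathcal P_i)=0$ for all $i$.
Thus \eqref{grT} is an isomorphism.

Now localize at the generic point of $Z$.
Since $Z$ is a component of $\mu({\rm Ch})$, the sheaf $\mathcal G$ becomes a nonzero coherent sheaf on a projective scheme over an Artin local ring.
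For large $n$, $\mult_Z(T_nP)$ is its Hilbert polynomial.
The degree of this polynomial is the maximum of $\dim\Lambda-\dim Z$ over the components $\Lambda$ of ${\rm Ch}$ with $\mu(\Lambda)=Z$.
By Fact \ref{inv} and Lemma \ref{fibre}, it equals $b-\frac12\dim\OO_Z$.
In particular the polynomial is nonzero, so $\cV(T_nP)=\cV(P)$ for large $n$.
\end{proof}

\begin{Proposition}\label{top}
Let $P\ne0$ be a finitely generated left $A$-module with $JP=P$.
Then every irreducible component of $\cV(P)$ of dimension $d(P)$ meets $\OO$.
The same holds for right modules with $PJ=P$.
\end{Proposition}

\begin{proof}
Lemma \ref{growth}, applied to $A$ itself, shows that $d(B_n)=2k$ for large $n$ and that $e(B_n)=O(n^{b-k})$.
Applied to $P$, it shows that $d(T_nP)=d(P)$ for large $n$.
By \eqref{Bn} and Corollary \ref{bimod},
\[
e(T_nP)=O(n^{b-k}).
\]
Let $Z$ be a component of $\cV(P)$ of dimension $d(P)$. Then $\mult_Z(T_nP)\le e(T_nP)$.
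By Lemma \ref{growth} we obtain $b-\frac12\dim\OO_Z\le b-k$, that is, $\dim\OO_Z\ge\dim\OO$.
As $\OO_Z\subset\overline\OO$, this forces $\OO_Z=\OO$.

For right modules, use the anti-automorphism of $U$ that is $-1$ on $\g$, together with $-\OO=\OO$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Apply Proposition \ref{top} with $I=\Ann M$ and $P=M$.
\end{proof}

\section{Proof of Theorems \ref{B} and \ref{A}}\label{proofs}

Let $\h\subset\g$ be a subalgebra, and put $m=\dim(\OO\cap\h^\perp)$.
If $\OO\cap\h^\perp\neq\emptyset$, let $\mathcal Z$ be the set of $m$-dimensional irreducible components of its closure.
Since $\OO$ is open in $\overline\OO$, each $Z\in\mathcal Z$ is a component of $\overline\OO\cap\h^\perp$, which is the support of
\[
R=\gr A/\h\cdot\gr A .
\]
The following lemma is what makes our constant independent of $\h$.

\begin{Lemma}\label{cut}
If $\OO\cap\h^\perp\ne\emptyset$, then $\displaystyle\sum_{Z\in\mathcal Z}\mult_Z(R)\deg Z\le e(A)$.
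\end{Lemma}

\begin{proof}
For a finitely generated graded $S(\g)$-module $E$, let $E^\circ$ be its quotient by the largest submodule supported in $\overline\OO\setminus\OO$.
Put $R_0=(\gr A)^\circ$.
We construct $x_1,\dots,x_{2k-m}\in\h$ such that the modules $R_i=(R_{i-1}/x_iR_{i-1})^\circ$ have the following properties:
\begin{enumerate}[(a)]
\item $R_i$ is Cohen--Macaulay of dimension $2k-i$ at every closed point of its support in $\OO$;
\item $d(R_i)=2k-i$ and $e(R_i)\le e(A)$.
\end{enumerate}
Each $R_i$ will be nonzero, because its support contains $\OO\cap\h^\perp$.

The Cohen--Macaulay locus of $\gr A$ is open and dense in $\overline\OO$ and is $\bG$-stable. Hence it contains $\OO$, and (a) and (b) hold for $i=0$.

Suppose that $R_i$ is constructed and that $2k-i>m$.
The variety of each associated prime of $R_i$ meets $\OO$, so by (a) it has dimension $2k-i$.
It is therefore not contained in $\h^\perp$.
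So a general $x_{i+1}\in\h$ is not a zero divisor on $R_i$.
Then $R_i/x_{i+1}R_i$ satisfies (a) for $i+1$, has dimension $2k-i-1$, and has the same degree as $R_i$.
Passing to $R_{i+1}$ changes nothing over $\OO$ and cannot increase the degree.
This completes the induction.

At the generic point of each $Z\in\mathcal Z$, the module $R$ is a quotient of $R_{2k-m}$.
So the sum in the lemma is at most $e(R_{2k-m})\le e(A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Take $I=\Ann M$, so that $JM=M$.
Regard $\tau^*$ as a right $U(\h)$-module, and consider the finitely generated right $A$-modules
\[
N=\tau^*\otimes_{U(\h)}A,\qquad X=NJ .
\]
The space $\Hom_\h(M,\tau)$ is the dual of $\tau^*\otimes_{U(\h)}M=N\otimes_AM$.
Since $JM=M$, the natural map $X\otimes_AM\to N\otimes_AM$ is surjective.
It therefore suffices to estimate $\dim X\otimes_AM$, and we may assume that $X\ne0$.

Filter $N$ by the images of $\tau^*\otimes A_j$.
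Then $\gr N$ is a quotient of $\tau^*\otimes_\C R$.
For the induced filtration, $\gr X$ is a submodule of $\gr N$.
In particular $\cV(X)\subset\overline\OO\cap\h^\perp$.

We have $XJ=X$ because $J^2=J$.
By Proposition \ref{top}, every component of $\cV(X)$ of dimension $d(X)$ meets $\OO$.
Hence $\OO\cap\h^\perp\neq\emptyset$ and $d(X)\le m$, so that
\[
d(X)+d(M)\le m+d(M)\le2k .
\]
If one of these two inequalities is strict, then $X\otimes_AM=0$ by Corollary \ref{bezout}.
This proves the last assertion of the theorem.

Otherwise $d(X)=m$, and the $m$-dimensional components of $\cV(X)$ belong to $\mathcal Z$.
By Lemma \ref{cut},
\[
e(X)\le\dim\tau\cdot\sum_{Z\in\mathcal Z}\mult_Z(R)\deg Z\le e(A)\dim\tau .
\]
Corollary \ref{bezout} now gives
\[
\dim X\otimes_AM\le C\,\frac{e(X)\,e(M)}{e(A)}\le C\cdot e(M)\cdot\dim\tau .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Evaluation at the origin of $G/H$, followed by restriction to the dense subspace $\pi_K$, gives an injection
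\[
\Hom_G(\pi,C^\infty(G/H,\tau))\hookrightarrow\Hom_\h(\pi_K,\tau).
\]
As a $\g$-module, $\pi_K$ is a finite direct sum of simple modules $M_i$, each of which is a $K$-translate of a single one.
Since ${\rm Ad}(G)\subset\bG$, they all have the annihilator $\Ann\pi_K$.
By Fact \ref{prim} (3), $d(M_i)=\frac12\dim\OO(\pi)$.
Moreover $\sum_ie(M_i)=e(\pi)$.
Apply Theorem \ref{B} to each $M_i$ and add the estimates.
\end{proof}

\begin{proof}[Proof of Corollary \ref{branch}]
An invariant form is determined by its restriction to the tensor product of the two Harish-Chandra modules.
This tensor product is an irreducible Harish-Chandra module for $G\times G'$, with orbit $\OO(\pi)\times\OO(\pi')$ and Bernstein degree $e(\pi)e(\pi')$.
The annihilator of the diagonal subalgebra $\g'$ consists of the pairs $(\xi,-{\rm pr}\,\xi)$, and $-\OO(\pi')=\OO(\pi')$.
So the first two assertions follow from Theorem \ref{B}, as in the preceding proof.
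The last one follows because ${\rm pr}(\OO(\pi))$ is stable under ${\rm Int}(\g')$.
\end{proof}

\section{Characters of Whittaker type}\label{whit}

Theorem \ref{B} allows any character $\psi$ of $\h$, but its hypothesis does not involve $\psi$.
Aizenbud and Gourevitch \cite{AG} ask when $\h^\perp$ can be replaced by the affine space
\[
\h^\perp_\psi=\{\xi\in\g^*\mid\xi|_\h=\psi\}.
\]
Corollary \ref{bezout} gives an answer in the following setting, which includes generalized Whittaker models.
Let $\g=\bigoplus_{i\in\mathbb Z}\g_i$ be the eigenspace decomposition for a semisimple element of $\g$.
Let $\h$ be a graded subalgebra containing $\g_i$ for all $i\le-2$.
Let $\psi$ be a character of $\h$ that vanishes on $\h\cap\g_i$ for $i\ne-2$.

\begin{Theorem}
There is a constant $C'$, depending only on these data, with the following property.
Let $\pi\in\hat G_{\rm smooth}$, and suppose that
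$\dim(\OO'\cap\h_\psi^\perp)\le\frac12\dim\OO'$ for every orbit $\OO'\subset\overline{\OO(\pi)}$. Then
\[
\dim\Hom_\h(\pi_K,\psi)\le C'\cdot e(\pi).
\]
\end{Theorem}

\begin{proof}
Take $I=\Ann\pi_K$ and $N=\psi\otimes_{U(\h)}A$.
Then $J\pi_K=\pi_K$ and $d(\pi_K)=k$, and $\Hom_\h(\pi_K,\psi)$ is dual to $N\otimes_A\pi_K$.
We estimate the growth of $N$ by means of the Kazhdan filtration $\mathcal K$, in which $\g_i$ has degree $i+2$.

Since $I$ is graded, $\gr^{\mathcal K}A$ is $\gr A$ with a new grading.
Let $\mathcal K_jN$ be the image of $\mathcal K_jA$.
A graded complement of $\h$ in $\g$ has positive Kazhdan degrees.
So, by the Poincar\'e--Birkhoff--Witt theorem, $\mathcal K_jN$ is finite-dimensional, and is zero for $j<0$.
Moreover $\gr^{\mathcal K}N$ is a quotient of
\[
R_\psi=\gr A\Big/\sum_{x\in\h}(x-\psi(x))\gr A .
\]
This is a finitely generated graded module over the positively graded polynomial ring $\C[\h^\perp_\psi]$, and it is supported in $\overline\OO\cap\h_\psi^\perp$.
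By hypothesis its support has dimension at most $k$, and each $k$-dimensional component $Z$ meets $\OO$.

Filter $\gr A$ by the powers of the ideal of $\overline\OO$.
The subquotients restrict to $\bG$-equivariant vector bundles on $\OO$, of total rank at most $e(A)$.
Hence the length of $R_\psi$ at the generic point of $Z$ is at most $e(A)$ times that of the scheme-theoretic intersection $\OO\cap\h^\perp_\psi$.
There are finitely many nilpotent orbits, so
\[
\dim\mathcal K_jN\le\bigl(C_1e(A)+o(1)\bigr)j^k
\]
with $C_1$ depending only on the data.

Finally $A_j\subset\mathcal K_{(i_0+2)j}A$, where $i_0$ is the largest index with $\g_{i_0}\ne0$.
So either $N=0$, or $d(N)<k$, or $d(N)=k$ and $e(N)\le C_2\,e(A)$, with $C_2$ depending only on the data.
The theorem follows from Corollary \ref{bezout}.
\end{proof}

\end{document}
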